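\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\tM}{\tilde M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\noindent{\sc Proof}: }{\hfill$\Box$\medskip}
\numberwithin{equation}{section}

\begin{document}
\title{Closed Lorentzian Manifolds with Parallel Spinors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a decomposition theorem of Cheeger--Gromoll and Bogomolov type for closed Lorentzian manifolds with a parallel spinor. It also covers all closed Ricci-flat Lorentzian manifolds with a lightlike Killing field. In the lightlike case a finite covering is a twisted product of a closed pp-wave and a curve of Ricci-flat metrics on a closed simply connected manifold or orbifold. In particular, the fundamental group is virtually polycyclic. We determine which twisted products are Ricci-flat and obtain closed Ricci-flat Lorentzian manifolds with holonomy algebras $\mathfrak{su}(r)\ltimes\R^{2r}$, $\mathfrak{sp}(r)\ltimes\R^{4r}$, $\mathfrak g_2\ltimes\R^7$ and $\mathfrak{spin}(7)\ltimes\R^8$.
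\end{abstract}

\section{Introduction}

A Killing spinor on a semi-Riemannian spin manifold is a non-trivial solution of $\nabla_X\varphi=\lambda X\cdot\varphi$ for a constant $\lambda$.For $\lambda=0$ it is a parallel spinor. The equation is strongly overdetermined, and one would like to know all geometries on which it can be solved.

In Riemannian signature there is a global answer. Complete manifolds with imaginary and real Killing spinors were described by H.~Baum \cite{Bau89} and Ch.~B\"ar \cite{Bar93}. A closed manifold with a parallel spinor is finitely covered by the product of a torus and of simply connected manifolds with holonomy $SU(r)$, $Sp(r)$, $G_2$ or $Spin(7)$. This combines the structure theorem of Cheeger and Gromoll \cite{CG71} with Wang's list \cite{Wan89}. In K\"ahler geometry it is the Bogomolov decomposition \cite{Bea83}.

Lorentzian Killing spinors were studied by Ch.~Bohle \cite{Boh03} and F.~Leitner \cite{Lei03}. Their characteristic new feature is that the Dirac current can be lightlike. For imaginary $\lambda$, Leitner reduces this case, locally and conformally, to Brinkmann spaces with parallel spinors. These are spaces with a parallel lightlike vector field $V$. Their holonomy algebras are known by the work of Th.~Leistner \cite{Leis07}, but their global structure has been understood only under additional assumptions. Leistner and Schliebner \cite{LS16} determined the universal covering of closed pp-waves, for which the bundle $V^\perp/V$ is flat. Ammann, Kr\"oncke and M\"uller \cite{AKM21} and Ammann, Gl\"ockle and Kr\"oncke \cite{AGK26} related spaces with parallel spinors to curves of Ricci-flat metrics. They assume from the start a product form with closed transversal factor. Closed Brinkmann spaces are geodesically complete \cite{MZ22}, and there are results on their Betti numbers and, under flatness assumptions, on their fundamental groups (cf. \cite{Lar10}, \cite{Sch15}, \cite{HKMZ}, \cite{HK26}).

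In this paper we prove the Lorentzian decomposition theorem. If a closed Lorentzian manifold has a parallel spinor with lightlike Dirac current, then its universal covering is
\[
\R\times\R^k\times Q,\qquad g=2\,du\,(\theta_u+H\,du)+|dx|^2+h_u .
\]
Here $h_u$ is a curve of metrics with special holonomy on a \emph{closed} simply connected space $N$. Either $Q=N\times\R$, or $Q$ is a Seifert circle bundle over the orbifold $N$, and $\theta_u$ is a connection form with harmonic curvature. We also determine the deck transformations. Up to finite coverings this reduces the classification to that of closed pp-waves and of closed Ricci-flat Riemannian spaces. The proof uses the spinor only through the Ricci tensor, and it applies to every closed Ricci-flat Lorentzian manifold with a lightlike Killing field as well.

The Riemannian argument does not carry over directly. The leaves of $V^\perp$ may be dense, so that no group acts cocompactly on them. The orbits of $V$ need not form a reasonable quotient, and no invariant complement to $V^\perp$ is available. Finally, the curvature of $V^\perp/V$ has components transversal to the leaves, which are invisible to the geometry of a single leaf.

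Section 2 collects the basic facts and contains a Bochner theorem for lightlike Killing fields (Proposition \ref{bochner}). In section 3 we split the leaves and show that the flow of $V$ on the universal covering is proper or periodic (Proposition \ref{product}). The normal form of the metric is derived in section 4 (Proposition \ref{normal}). The last section treats the fundamental group, the Ricci-flat case and the spinors. All results are collected in Theorem \ref{main}, which is followed by examples.

\section{Basic facts on parallel spinors}

Let $(M^n,g)$, $n=m+2\geq3$, be a connected Lorentzian manifold. Closed means compact without boundary. We use $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and $\Delta=\dv\operatorname{grad}$, and $\delta$ is the codifferential. Norms of $2$-forms are tensor norms, and $2\alpha\beta=\alpha\otimes\beta+\beta\otimes\alpha$ for $1$-forms.

Whenever spinors occur, $M$ is oriented, time-oriented and spin. The Dirac current of $\varphi$ is given by $g(V_\varphi,X)=-\langle X\cdot\varphi,\varphi\rangle$. For a Killing spinor it is causal and has no zeros, and every vector $X$ with $X\cdot\varphi=0$ is an isotropic multiple of $V_\varphi$. For a parallel spinor one has $Ric(X)\cdot\varphi=0$ (cf. \cite[section 2]{Lei03}).

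\begin{prop}\label{spinor}
Let $\varphi$ be a Killing spinor with $\lambda\in\R$ on a closed Lorentzian manifold. Then $\lambda=0$ and $V=V_\varphi$ is parallel. Either $V$ is timelike and $Ric=0$, or $V$ is lightlike and
\begin{equation}\label{null}
Ric(X,\cdot)=0\qquad\mbox{for all }X\in V^\perp .
\end{equation}
\end{prop}

\begin{proof}
The gradient of $\langle\varphi,\varphi\rangle$ is $-2\lambda V$. It must vanish somewhere, so $\lambda=0$. The Ricci endomorphism takes its values in the isotropic multiples of $V$, and the rest follows.
\end{proof}

The timelike case is classical. Let $V$ be a timelike Killing field of length $f$ on a closed Ricci-flat manifold, and put $\eta=V^\flat/f^2$. On local quotients by the flow one has $\Delta f=-\frac14f^3|d\eta|^2$. By the minimum principle $f$ is constant and $d\eta=0$, so $V$ is parallel (cf. \cite{RS98}). Then $g+2f^2\eta^2$ is a Ricci-flat Riemannian metric with the same Levi-Civita connection. By \cite{CG71} the universal covering is $\R^{1,k}\times N$ with $N$ closed.

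Now let $V$ be a parallel lightlike field on any Lorentzian manifold. Then $R(V,\cdot)=0$ and $R(\cdot,\cdot)V=0$. The distribution $V^\perp$ is integrable, and its \emph{leaves} are totally geodesic. The \emph{screen bundle} $\cS=V^\perp/V$ inherits a Euclidean metric and a metric connection. On a leaf, $g$ is the pull-back of a Riemannian metric on the \emph{local quotients} by the orbits of $V$. Their Levi-Civita connection $D$ pulls back to the connection of $\cS$, and their Ricci tensor pulls back to $Ric|_{V^\perp}$. Objects on a leaf which come from the local quotients are called \emph{basic}. Spinors with Dirac current proportional to $V$ are annihilated by $V$. They can be identified with the spinors of $\cS$, compatibly with the connections (cf. \cite{Leis07}, \cite{AGK26}).

Condition (\ref{null}) alone forces a lightlike Killing field to be parallel. The last step of the proof is the Bochner argument known for quasi-Einstein metrics (cf. \cite{Cas10}).

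\begin{prop}\label{bochner}
A lightlike Killing field $V$ on a closed Lorentzian manifold, for which (\ref{null}) holds, is parallel.
\end{prop}

\begin{proof}
The skew endomorphism $J=\nabla V$ satisfies $JV=0$, so it induces a skew endomorphism $J_\cS$ of $V^\perp/V$. We have
\[
0=\tfrac12\Box\, g(V,V)=-\tr J^2-Ric(V,V)=|J_\cS|^2 .
\]
Hence $V^\perp$ is integrable, and locally $V^\flat=e^wdu$. From $L_VV^\flat=0$ we get $V(w)=0$. So $V$ is a Killing field for $\bar g=e^{-w}g$ with closed dual form, i.e. it is parallel for $\bar g$.

Let $h$ be the metric which $g$ induces on a local quotient of a leaf. We apply the formula for the conformal change of the Ricci tensor to $g=e^w\bar g$ and to $h=e^w\bar h$. The equations $Ric(V,\cdot)=0$ and $Ric|_{V^\perp}=0$ then become
\[
\Delta_hw=-|dw|^2,\qquad Ric_h=\operatorname{Hess}_hw+\tfrac12\,dw\otimes dw ,
\]
where $dw$ is restricted to the leaf. Bochner's formula gives
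\[
\tfrac12\Delta_h|dw|^2=|\operatorname{Hess}_hw|^2-\tfrac12\langle dw,d|dw|^2\rangle+\tfrac12|dw|^4 .
\]
The restriction of $dw$ to $V^\perp$ is determined by $dV^\flat=dw\wedge V^\flat$. Therefore $|dw|^2$ is a smooth function on all of $M$. At its maximum the last formula shows that it vanishes. Thus $dV^\flat=0$.
\end{proof}

\section{The leaves $L_u$}

In this section $(M,g)$ is closed, $V$ is parallel and lightlike, and (\ref{null}) holds. Let $\tM$ be the universal covering, $\Gamma=\pi_1(M)$, and let $\Phi_t$ be the flow of $V$. On $\tM$ we have $V^\flat=du$, and $u\circ\gamma=u+p(\gamma)$ defines a homomorphism $p:\Gamma\to\R$. Its image is non-zero, since $u$ has no critical point. The leaves in $M$ are closed if $p(\Gamma)$ is cyclic, and dense otherwise.

We fix a lightlike field $Z_0$ on $M$ with $g(V,Z_0)=1$ and put $\theta_0=Z_0^\flat$. The flow of $Z_0$ identifies $\tM$ with $\R\times L_0$. So the leaves $L_u$, the level sets of $u$, are connected, simply connected and mutually diffeomorphic. The Riemannian metric $g_R=g+(\theta_0-V^\flat)^2$ restricts to the complete metric $g+\theta_0^2$ on each leaf $L$. For it the projections to the local quotients are Riemannian submersions, and the local quotients are Ricci-flat. A curve in $L$ is \emph{horizontal} if $\theta_0$ vanishes on it. Horizontal geodesics are meant with respect to $g_R|_L$.

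For $z,z'\in L$ let $d(z,z')$ be the infimum of the $g$-lengths of the curves in $L$ from $z$ to $z'$. This pseudo-distance vanishes on each orbit of $V$, and hence on each orbit closure.

\begin{lemma}\label{dist}
There is a horizontal geodesic of length $d(z,z')$ from $z$ to a point in the closure of the orbit of $z'$.
\end{lemma}

\begin{proof}
The field $a=\nabla_VZ_0\in V^\perp$ is bounded and $L_V\theta_0=g(a,\cdot)$. Since the flow preserves $g$, we get
\[
|(\Phi_s^*\theta_0-\theta_0)(X)|\leq C\,|s|\,|X|_g\qquad\mbox{for }X\in TL .
\]
For a curve $c$ from $z$ to $z'$, the equation $\dot s=-(\Phi_s^*\theta_0)(\dot c)$ with $s(0)=0$ is therefore solvable along all of $c$. The curve $\Phi_{s(t)}c(t)$ is horizontal, and its $g_R$-length is the $g$-length of $c$. So $d(z,z')$ is the $g_R$-distance from $z$ to the orbit closure of $z'$. A $g_R$-geodesic which realizes this distance has $g$-length at least $d(z,z')$. Hence it is horizontal.
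\end{proof}

The next lemma is the splitting theorem of \cite{CG71}, with the proof of \cite{EH84} carried out on the local quotients (cf. \cite{Heb86} for transversal comparison geometry).

\begin{lemma}\label{line}
Let $c:\R\to L$ be a horizontal geodesic with $d(c(s),c(t))=|s-t|$. Then $\dot c(0)$ is the value of a parallel section of $\cS|_L$.
\end{lemma}

\begin{proof}
The functions $b^\pm(z)=\lim_{t\to\infty}(d(z,c(\pm t))-t)$ are basic and $1$-Lipschitz for $d$. Their sum is non-negative and vanishes on $c$. By Lemma \ref{dist} and a limit, each $z\in L$ is the origin of a horizontal $d$-minimizing ray $\sigma$ with $b^+(\sigma(t))=b^+(z)-t$.

A variation of $\sigma$ in a chain of local quotients lifts to curves in $L$ of the same $g$-length. Hence $\sigma$ has no conjugate points for the Jacobi equation of the local quotients. For $T>0$ the horizontal exponential map at $\sigma(T)$, followed by the projection to a local quotient at $z$, is thus a local diffeomorphism near $-T\dot\sigma(T)$. The norm $r$ of its inverse is smooth near $z$ and satisfies
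\[
d(\cdot,\sigma(T))\leq r,\qquad r(z)=T,\qquad\Delta r(z)\leq(m-1)/T ,
\]
the last by the Riccati comparison along $\sigma$. So $b^+(z)+r-T$ is an upper barrier for $b^+$ at $z$. Letting $T\to\infty$, we see that $b^+$ is superharmonic in the barrier sense on every local quotient. The same holds for $b^-$.

By Calabi's maximum principle the zero set of $b^++b^-$ is open, hence all of $L$. It follows that $b^+$ is harmonic and smooth, with $|db^+|=1$. By Bochner's formula its gradient is parallel, and along $c$ it equals $-\dot c$.
\end{proof}

Let $E_u$ be the space of parallel sections of $\cS|_{L_u}$ and $k(u)$ its dimension. For an orthonormal basis $(e_a)$ of $E_u$, the forms $g(e_a,\cdot)$ are closed on $L_u$. Their primitives form a basic map $x:L_u\to\R^{k(u)}$, which is affine along horizontal geodesics.

\begin{lemma}\label{bounded}
On every leaf the fibres of $x$ have bounded $d$-diameter.
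\end{lemma}

\begin{proof}
Let $u_j\to u$. Parallel transport depends continuously on the curve, so orthonormal systems in $E_{u_j}$ subconverge to an orthonormal system in $E_u$. Hence $k$ is upper semicontinuous. It is also invariant under $p(\Gamma)$. If $p(\Gamma)$ is dense, $k$ is therefore constant. In any case $k$ is constant on the closure of each set $u_0+p(\Gamma)$.

Suppose the assertion fails on $L_{u_0}$. By Lemma \ref{dist} there are $d$-minimizing horizontal geodesics $c_j:[-j,j]\to L_{u_0}$ on which $x$ is constant. They are orthogonal to $E_{u_0}$. We move $\dot c_j(0)$ into a compact set by deck transformations and pass to a limit. This gives a horizontal geodesic $c:\R\to L_u$ with $u$ in the closure of $u_0+p(\Gamma)$. It is orthogonal to $k(u_0)=k(u)$ orthonormal parallel sections, that is, to all of $E_u$.

Every curve in $L_u$ is a $C^1$-limit of curves in the nearby leaves. So $d$ is upper semicontinuous, and $c$ is $d$-minimizing. This contradicts Lemma \ref{line}.
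\end{proof}

To control the orbits of $V$ we use the following result. A \emph{transversal Killing field} is a basic section of the normal bundle which is Killing on the local quotients.

\begin{theorem}\label{molino} (\cite[Chapter 5, Appendix D]{Mol88}, cf. \cite{AC22})
Let a Riemannian foliation with complete bundle-like metric be given on a simply connected manifold. There is a Lie algebra $\mathfrak a$ of transversal Killing fields which, together with the foliation, spans the tangent spaces of the closures of its leaves. If $\mathfrak a=0$, then all leaves are closed. In this case the leaf space is a complete Riemannian orbifold, and its isotropy groups are the holonomy groups of the leaves.
\end{theorem}

\begin{prop}\label{leaf}
The orbits of $V$ in $L_u$ are closed. The orbit space is a Riemannian product $\R^{k(u)}\times N_u$ with a closed Ricci-flat orbifold $N_u$.
\end{prop}

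\begin{proof}
We apply Theorem \ref{molino} to the orbits of $V$ in $L_u$. Let $\xi\in\mathfrak a$. Since $x$ is constant on orbit closures, $\xi$ is orthogonal to $E_u$. The Killing equation then gives $D_e\xi=0$ for $e\in E_u$. So $|\xi|^2$ is constant along the horizontal geodesics tangent to $E_u$, and all its values are taken on $x^{-1}(0)$. It is also constant on orbit closures. By Lemmas \ref{dist} and \ref{bounded} all its values are taken on a compact set, so it has a maximum.

Now $\frac12\Delta|\xi|^2=|D\xi|^2$, and the strong maximum principle shows that $\xi$ is parallel. Thus $\xi\in E_u$, and $\xi=0$. The flows of the commuting parallel fields $e_a$ split the complete orbifold $L_u/V$. The factor $N_u=x^{-1}(0)/V$ is compact by Lemma \ref{bounded}.
\end{proof}

\begin{lemma}\label{period}
If one orbit of $V$ in $\tM$ is periodic, then $\Phi_T=id$ on $\tM$ for some $T>0$.
\end{lemma}

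\begin{proof}
Let $z\in L$ be periodic. Its orbit has finite holonomy by Proposition \ref{leaf}. So there is $T>0$ with $\Phi_T(z)=z$ and $d\Phi_T(X)=X+\nu(X)V$ on $T_zL$, where $\nu$ is a linear form with $\nu(V)=0$.

Let $c_0$ be the horizontal geodesic with $\dot c_0(0)=X$. We have $\nabla_{\dot c_0}\dot c_0=\mu V$ for a function $\mu$. Solving $\ddot t=-\mu$ with $t(0)=\dot t(0)=0$, we obtain a $g$-geodesic $c(s)=\Phi_{t(s)}c_0(s)$, defined on all of $\R$. The $g$-geodesics $\Phi_Tc(s)$ and $\Phi_{s\nu(X)}c(s)$ have the same initial velocity. Hence $c(s)$ is fixed by $\Phi_{T-s\nu(X)}$. If $\nu(X)\neq0$, there would be arbitrarily small periods near $c(T/\nu(X))$, which is impossible because $V$ has no zeros. So $\nu=0$.

A linear isometry of $T_z\tM$ which fixes $V^\perp$ pointwise maps $Z_0$ to a lightlike vector in $Z_0+\R V$, hence to $Z_0$. Therefore $d\Phi_T=id$ at $z$, and $\Phi_T=id$.
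\end{proof}

We let $G=\R$ if there are no periodic orbits. Otherwise $G=\R/\ell\Z$, where $\ell$ is the minimal period of the flow.

\begin{prop}\label{product}
The number $k=k(u)$ is constant. There is a simply connected manifold $Q$ with an effective, proper, locally free $G$-action and closed quotient $N=Q/G$, such that $\tM$ is equivariantly diffeomorphic to $\R\times\R^k\times Q$. The metric takes the form
\begin{equation}\label{prelim}
g=2\,du\,\vartheta+|dx|^2+h_u ,
\end{equation}
where $h_u$ is a smooth curve of Ricci-flat metrics on $N$, and $\vartheta$ is a $G$-invariant $1$-form with $\vartheta(V)=1$.
\end{prop}

\begin{proof}
By Proposition \ref{leaf} the leaf $L_u$ is diffeomorphic to $\R^{k(u)}\times Q_u$ with $Q_u=x^{-1}(0)$. If $G=\R$, the orbits have no holonomy. Then $Q_u\cong N_u\times\R$ with a closed simply connected manifold $N_u$ of dimension $m-k(u)$. If $G$ is a circle, $Q_u$ is a closed simply connected manifold of dimension $m+1-k(u)$. In both cases the top degree of the homology of $L_u$ determines $k(u)$. So $k$ is constant.

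The spaces $E_u$ form a smooth bundle over $\R$. Indeed, $E_{u_0}$ is the common fixed space of the parallel transports around finitely many loops in $L_{u_0}$. Move these loops to $L_u$ with the flow of $Z_0$. For $u$ near $u_0$ their common fixed space contains $E_u$ and has dimension at most $k$. So $E_u$ is the kernel of a smooth family of linear maps of constant rank. We can thus choose $e_a$ and $x$ smoothly in $u$. Then $\pi=(u,x):\tM\to\R^{k+1}$ is a $G$-invariant submersion with connected fibres.

If $G$ is a circle, these fibres are compact, and $\pi$ is equivariantly locally trivial. Let $G=\R$. A fibre of $\pi$ contains a cross section $\Sigma\cong N_u$ of the flow. Since $\Sigma$ is compact, it extends to a smooth family of compact hypersurfaces $\Sigma'$, transversal to $V$, in the nearby fibres. Each $\Sigma'$ covers the orbit space of its fibre, which is simply connected. So $\Sigma'$ is again a cross section, and $\pi$ is equivariantly locally trivial in this case too.

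We trivialize the family $N_u$ and extend this trivialization by the flows of the $e_a$. This identifies $\tM/G$ with $\R\times\R^k\times N$ so that the orbit space of $L_u$ carries the metric $|dx|^2+h_u$. An invariant connection lifts the identification to $\tM$. The tensor $g-|dx|^2-h_u$ is invariant and vanishes on the leaves, so it equals $2\,du\,\vartheta$. Inserting $V$ gives $\vartheta(V)=1$.
\end{proof}

We use Hodge theory and elliptic operators on the closed orbifold $N$ as on a manifold. Since $Q$ is simply connected, $b_1(N)=0$. By Bochner's formula $(N,h_u)$ has no Killing fields, and in particular no parallel fields.

\section{Normal forms on the universal covering}

For any metric (\ref{prelim}) the field $V$ is Killing with closed dual form, hence parallel. Let $Z$ be the lift of $\partial_u$ with $\vartheta(Z)=0$. It is lightlike and $G$-invariant, and $Z^\flat=\vartheta$. We denote by $F$ and $\kappa$ the restrictions of $d\vartheta$ and $d\vartheta(Z,\cdot)$ to the leaves. They are basic, i.e. forms on $\R^k\times N$ depending on $u$. A dot means $\partial_u$. For $X,Y,W\in\cS$ we put
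\[
B(X,Y)=g(\nabla_XZ,Y),\qquad T(W;X,Y)=g(R(X,Y)Z,W).
\]

\begin{lemma}\label{curv}
We have $B=\frac12(\dot h+F)$ and
\begin{eqnarray}
2\,T(W;X,Y)&=&(D_X\dot h)(Y,W)-(D_Y\dot h)(X,W)-(D_WF)(X,Y),\label{T}\\
2\,Ric(Y,Z)&=&(\dv\dot h-d\tr\dot h+\delta F)(Y),\label{RicYZ}\\
Ric(Z,Z)&=&\dv\kappa-\tfrac12\partial_u\tr\dot h-\tfrac14|\dot h|^2+\tfrac14|F|^2 .\label{RicZZ}
\end{eqnarray}
\end{lemma}

\begin{proof}
The first formula is $2\nabla Z^\flat=L_Zg+dZ^\flat$, restricted to a leaf. Since $\nabla Z$ takes values in $V^\perp$ and $\nabla_VZ=0$, we have $T(W;X,Y)=(D_XB)(Y,W)-(D_YB)(X,W)$. With $dF=0$ this gives (\ref{T}), and a trace gives (\ref{RicYZ}). For (\ref{RicZZ}) we use
\[
Ric(Z,Z)=\dv(\nabla_ZZ)-Z(\dv Z)-\tr(\nabla Z\circ\nabla Z).
\]
Here $\nabla_ZZ$ is the invariant field dual to $d\vartheta(Z,\cdot)$, and its divergence is $\dv\kappa$. Moreover $\dv Z=\frac12\tr\dot h$ and $\tr(\nabla Z\circ\nabla Z)=\frac14(|\dot h|^2-|F|^2)$.
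\end{proof}

We return to the universal covering of our closed manifold and choose the gauge of \cite{AKM21}. The elliptic operator $\xi\mapsto\dv L_\xi h_u$ on $N$ is invertible, because there are no Killing fields. So after a $u$-dependent diffeomorphism of $N$ we may assume $\dv\dot h=0$. The variation of the scalar curvature then gives $\Delta\tr\dot h=0$, i.e. $\tr\dot h$ depends only on $u$. By (\ref{null}) and (\ref{RicYZ}), the form $F$ is closed and coclosed on $\R^k\times N$ for every $u$.

\begin{lemma}\label{affine}
On each leaf $F=F'+F''$, where $F'$ is a $2$-form on $\R^k$ with affine coefficients and $F''$ is a harmonic $2$-form on $N$.
\end{lemma}

\begin{proof}
For $W\in E_u$ formula (\ref{T}) reads
\begin{equation}\label{TW}
D_WF=-2\,T(W;\cdot,\cdot).
\end{equation}
Since $W$ is parallel along the leaf, $R(X,Y)W\in\R V$ for $X,Y\in V^\perp$. Hence $T(W;\cdot,\cdot)$ does not change if $Z$ is replaced by the $\Gamma$-invariant field $Z_0$. So it is bounded, and $|F|\leq C(1+|x|)$.

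We expand $F$ in the products of constant forms on $\R^k$ and eigenforms of the Hodge Laplacian of $N$. A coefficient which belongs to the eigenvalue $\mu\geq0$ solves $\Delta f=\mu f$ on $\R^k$ and grows at most linearly. By the Fourier transform it vanishes if $\mu>0$, and it is affine if $\mu=0$. As $b_1(N)=0$, there are no mixed terms. We obtain $F=F'+F''(x)$, with $F''(x)$ harmonic on $N$. Finally, $dF=0$ shows that $F''$ does not depend on $x$.
\end{proof}

A non-constant $F'$ would produce holonomy of $\cS$ in directions along which every single leaf is flat. This is locally possible, but compactness excludes it.

\begin{lemma}\label{constant}
The form $F'$ has constant coefficients on each leaf.
\end{lemma}

\begin{proof}
Fix a leaf $L$ with space of parallel sections $E$. By (\ref{TW}) and Lemma \ref{affine}, the restriction $\tau$ of $T$ to $E\times E\times E$ is a constant tensor, and we must show $\tau=0$. Moreover, for $W,X\in E$ the value $T(W;X,Y)$ depends only on the $E$-component of $Y$. Define
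\[
\Lambda:E\to\operatorname{Sym}^2E^*,\qquad\Lambda(A)(X,Y)=\tau(X;Y,A)+\tau(Y;X,A).
\]
We also consider the function $K:L\to\operatorname{Sym}^2E^*$ given by $K(X,Y)=g(R(X,Z_0)Z_0,Y)$. It comes from a smooth section of $\operatorname{Sym}^2\cS^*$ over $M$, so $dK$ is bounded with respect to $g_R$. Since $V$ is parallel, $\nabla_VR=L_VR=0$. Therefore
\[
V(K)=\Lambda(a_E),
\]
where $a_E$ is the $E$-component of $a=\nabla_VZ_0$.

Let $W\in E$ be orthogonal to $\ker\Lambda$, say $W=\Lambda^*c$. On $L$ we define the bounded $1$-form
\[
\beta=g(\nabla_{\!\cdot}\,Z_0,W)-d\langle K,c\rangle .
\]
It satisfies $\beta(V)=g(a,W)-\langle\Lambda(a_E),c\rangle=0$. As $\nabla W\in\R V$ along $L$ and $g(\nabla Z_0,V)=0$, we have $d\beta=T(W;\cdot,\cdot)$, which is basic. So $\beta$ is a bounded $1$-form on $\R^k\times N$, whose differential restricts to the constant form $\tau(W;\cdot,\cdot)$ on $\R^k$. Stokes' theorem on large discs gives
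\begin{equation}\label{perp}
\tau(W;\cdot,\cdot)=0\qquad\mbox{for }W\perp\ker\Lambda .
\end{equation}

By the first Bianchi identity the cyclic sum of $\tau$ vanishes. For $A\in\ker\Lambda$ this implies $\tau(A;X,Y)=-2\,\tau(X;Y,A)$. Together with (\ref{perp}) it follows that $\tau$ vanishes as soon as one of its arguments is orthogonal to $\ker\Lambda$. On $\ker\Lambda$ the tensor $\tau$ is totally skew, and so it vanishes by the Bianchi identity.
\end{proof}

\begin{definition}\label{factor}
A \emph{compact factor} $(Q,h_u,\theta_u)$ for the group $G=\R$ or $G=\R/\ell\Z$ consists of
\begin{enumerate}
\item a simply connected manifold $Q$ with an effective, proper, locally free $G$-action, generated by a field $V$, such that $N=Q/G$ is closed,
\item a smooth curve $h_u$, $u\in\R$, of Ricci-flat metrics on $N$ with $\dv\dot h_u=0$,
\item a smooth curve $\theta_u$ of invariant $1$-forms on $Q$ with $\theta_u(V)=1$, such that $F_u=d\theta_u$ is harmonic and $\dot\theta_u$ is coclosed on $(N,h_u)$.
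\end{enumerate}
We associate with it the function $s_u=\frac14|F_u|^2-\frac14|\dot h_u|^2-\frac12\partial_u\tr\dot h_u$ on $N$.
\end{definition}

If $G=\R$, then $N$ is a manifold, possibly a point. The form $F_u$ is exact and harmonic, hence zero, and we can take $Q=N\times\R$ and $\theta_u=dv$. If $G$ is a circle, then $Q$ is closed and simply connected, and so $F_u\neq0$.

\begin{prop}\label{normal}
There are a compact factor and a function $H$ on $\R\times\R^k\times N$ such that $\tM$ is isometric to
\begin{equation}\label{nf}
\R\times\R^k\times Q,\qquad g=2\,du\,(\theta_u+H\,du)+|dx|^2+h_u .
\end{equation}
Conversely, every metric of this form satisfies (\ref{null}), and $Ric=(s_u-\Delta H)\,du^2$, where $\Delta$ is the Laplacian of $\R^k\times N$.
\end{prop}

\begin{proof}
By Lemma \ref{constant} we have $F'=\langle\Omega(u)\,\cdot,\cdot\rangle$ with a skew matrix $\Omega(u)$. The substitution $x=O(u)\tilde x$ with orthogonal $O(u)$ replaces $\Omega$ by $O^{-1}\Omega O+2O^{-1}\dot O$. Solving $\dot O=-\frac12\Omega O$, we achieve $F'=0$.

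Let $\theta_u$ be the restriction of $\vartheta$ to $\{u\}\times\{0\}\times Q$. Then $\vartheta-\theta_u$ is closed and basic on each leaf. Moving the points along the orbits by a function $\chi(u,x,y)$, $y\in N$, changes $\vartheta$ by $d\chi$. A first such change gives $\vartheta=\theta_u+H\,du$. A second one, with $\chi=\chi(u,y)$ and $\Delta\dot\chi=\delta\dot\theta_u$, makes $\dot\theta_u$ coclosed. The converse follows from Lemma \ref{curv}, since now $\kappa=\dot\theta_u-dH$ on the leaves.
\end{proof}

\section{Closed manifolds with parallel spinors}

It remains to descend from $\tM$ to $M$. By a \emph{pp-wave} we mean
\[
P=\R\times\R^k\times G,\qquad\bar g=2\,du\,(dv+\bar H(u,x)\,du)+|dx|^2 .
\]
It is a \emph{plane wave} if $\bar H$ is a polynomial of degree at most two in $x$. We consider isometries of $P$ of the form
\begin{equation}\label{iso}
\bar\gamma(u,x,v)=\big(u+p,\ Ax+b(u),\ v-\langle\dot b(u),Ax\rangle+c(u)\big),\qquad A\in O(k).
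\end{equation}
For a compact factor let $\cA$ be the group of all pairs $(p,f)$ such that $p\in\R$ and $f$ is an equivariant diffeomorphism of $Q$ with $f^*h_{u+p}=h_u$ and $f^*\theta_{u+p}=\theta_u$ for all $u$. It contains $G$ in its centre. The map $((u,x,v),q)\mapsto(u,x,\Phi_vq)$ identifies $(P\times Q)/G$ with $\R\times\R^k\times Q$.

\begin{definition}\label{twisted}
Let the following data be given:
\begin{enumerate}
\item a torsion-free group $\Gamma$ which acts properly and cocompactly on a pp-wave $P$ by isometries $\bar\gamma$ of the form (\ref{iso}),
\item a compact factor and a homomorphism $\gamma\mapsto(p,f_\gamma)\in\cA$, with the same $p$ as in $\bar\gamma$,
\item a $\Gamma$-invariant function $H_1$ on $\R\times\R^k\times N$ with mean value zero on each fibre $(N,h_u)$.
\end{enumerate}
The \emph{twisted product} of these data is $\Gamma\backslash(P\times Q)/G$, where $\gamma$ acts by $(\bar\gamma,f_\gamma)$. It carries the metric (\ref{nf}) with $H=\bar H+H_1$.
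\end{definition}

The action of $\Gamma$ on $(P\times Q)/G$ is isometric, proper and cocompact. It is free because $\Gamma$ is torsion-free. So a twisted product is a closed Lorentzian manifold. For $G=\R$ it is a flat bundle with fibre $N$ over the closed pp-wave $\Gamma\backslash P$. If $G$ is a circle, it is a bundle with fibre $Q$ over $\Gamma\backslash\R^{k+1}$.

\subsection{The fundamental group}

Let $M$ be as in section 3, with $\tM$ in the normal form (\ref{nf}). We write $\bar H(u,x)$ for the mean value of $H$ over $(N,h_u)$, and $H_1=H-\bar H$. The function $\bar H$ defines a pp-wave $P$.

\begin{lemma}\label{deck}
Every deck transformation $\gamma$ is induced by a pair $(\bar\gamma,f)$, where $\bar\gamma$ is an isometry (\ref{iso}) of $P$ and $(p(\gamma),f)\in\cA$. The pair is unique up to $G$, and $\gamma$ preserves $H_1$.
\end{lemma}

\begin{proof}
The isometry $\gamma$ preserves $V$ and maps $E_u$ to $E_{u+p}$. So on $\tM/G$ it has the form $(u,x,y)\mapsto(u+p,A_ux+b(u),f_u(y))$, with isometries $f_u:(N,h_u)\to(N,h_{u+p})$. The field $\gamma^*Z$ projects to $\partial_u+\xi_0+\xi_1$, where
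\[
\xi_0=-A_u^{-1}(\dot A_ux+\dot b),\qquad\xi_1=-(df_u)^{-1}\dot f_u .
\]
Hence $\gamma^*B=B+D(\xi_0+\xi_1)^\flat$. The tensors $B$ and $\gamma^*B$ have no components along $\R^k$, and so $\dot A_u=0$. The symmetric part along $N$ gives $L_{\xi_1}h_u=f_u^*\dot h_{u+p}-\dot h_u$. The right side is divergence-free, hence $L^2$-orthogonal to the left side. So $\xi_1$ is a Killing field and vanishes. Thus $A=A_u$ and $f_u$ do not depend on $u$.

Let $f$ be the diffeomorphism of $Q$ which $\gamma$ induces over $(u,x)=(0,0)$. Then
\[
\gamma(u,x,q)=(u+p,\,Ax+b(u),\,\Phi_\psi f(q))
\]
with a function $\psi(u,x,y)$ that vanishes for $(u,x)=(0,0)$. On the leaves $\gamma^*\vartheta=(\gamma^*Z)^\flat=\vartheta+\xi_0^\flat$. This means
\[
\partial_x\psi=-A^{-1}\dot b,\qquad d_N\psi=\theta_u-f^*\theta_{u+p}.
\]
The $u$-derivative of the second equation shows that $d_N\dot\psi$ is coclosed, hence zero. Therefore $\psi=-\langle\dot b,Ax\rangle+c(u)$ and $(p,f)\in\cA$. The equation $\gamma^*g=g$ now reduces to
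\begin{equation}\label{Hshift}
H\circ\gamma-H=\langle\ddot b,Ax\rangle-\dot c-\tfrac12|\dot b|^2 .
\end{equation}
The right side does not depend on $y$. So $H_1$ is invariant and $\bar H$ satisfies (\ref{Hshift}), which says that $\bar\gamma$ is an isometry. The construction shows the uniqueness.
\end{proof}

\begin{prop}\label{group}
The group $\pi_1(M)$ is virtually polycyclic, and a finite covering of $M$ is a twisted product. If the leaves in $M$ are dense, then $h_u$ and $\theta_u$ do not depend on $u$, and one can take $f_\gamma=id$.
\end{prop}

\begin{proof}
Lemma \ref{deck} gives a homomorphism $\Gamma\to\cA/G$. The group $\cA$ acts on $\R\times Q$ as a closed group of isometries of the Riemannian metric $du^2+\theta_u^2+h_u$. So it is a Lie group which acts properly. As $N$ is compact, $p(\cA)$ is closed in $\R$ and the kernel of $p$ on $\cA/G$ is compact. This kernel is finite, since $N$ has no Killing fields.

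If $p(\Gamma)$ is cyclic, the image of $\Gamma$ in $\cA/G$ has an infinite cyclic subgroup of finite index, and this subgroup lifts to $\cA$. If $p(\Gamma)$ is dense, then $p(\cA)=\R$. The Lie algebra of $\cA$ then yields a field $\xi$ on $N$ with $\dot h_u=-L_\xi h_u$. Since $\dv\dot h_u=0$, we get $\dot h_u=0$. The harmonic form $F_u$ lies in a fixed cohomology class, so it is constant. Then $\dot\theta_u$ is harmonic, hence zero. Thus $\cA/G$ is the product of $\R$ and a finite group.

In both cases a subgroup $\Gamma'$ of finite index has a homomorphic lift $\gamma\mapsto(p(\gamma),f_\gamma)\in\cA$, with $f_\gamma=id$ in the dense case. It determines the maps $\bar\gamma$, which form an action of $\Gamma'$ on $P$. If $G=\R$, then $\tM=P\times N$. If $G$ is a circle, both $\tM$ and $P$ map properly and equivariantly onto $\R^{k+1}$. So the action on $P$ is proper and cocompact.

The kernel of $p$ in $\Gamma'$ acts properly on the leaf $u=0$ of $P$. For $G=\R$ it acts by affine maps $(x,v)\mapsto(Ax+b,v+\langle\xi,x\rangle+c)$, which form an extension of $O(k)$ by a Heisenberg group. If $G$ is a circle, it acts properly on $\R^k$ by Euclidean motions. Up to a finite kernel it is therefore a discrete subgroup of an amenable Lie group with finitely many components. Such groups are virtually polycyclic \cite{Mil77}. Since $p(\Gamma')$ is finitely generated abelian, $\Gamma$ is virtually polycyclic. In particular, $\Gamma'$ can be chosen torsion-free.
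\end{proof}

\subsection{The Ricci-flat case}

Let $\bar s(u)$ be the mean value of $s_u$ over $(N,h_u)$. The Liouville argument in the next proof is the one used in \cite{LS16} for pp-waves.

\begin{prop}\label{ricciflat}
A twisted product is Ricci-flat if and only if $P$ is a plane wave with $\Delta_x\bar H=\bar s(u)$, and $H_1$ is the function on $\R\times N$ with mean value zero and $\Delta_NH_1=s_u-\bar s(u)$.
\end{prop}

\begin{proof}
By Proposition \ref{normal}, $Ric=0$ is equivalent to the two equations $\Delta_x\bar H=\bar s$ and $\Delta H_1=s_u-\bar s$. The right side of (\ref{Hshift}) is affine in $x$. So the norm of $\operatorname{Hess}_x\bar H$ is $\Gamma$-invariant and bounded. If the first equation holds, the entries of this Hessian are bounded harmonic functions of $x$, hence constant in $x$.

The function $H_1$ is bounded, too. If the second equation holds, $H_1$ differs from the $x$-independent solution by a bounded harmonic function on $\R^k\times N$ with mean value zero. The expansion used for Lemma \ref{affine} shows that this difference vanishes. The converse is clear.
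\end{proof}

The $x$-independent solution $H_1$ is unique, so it is automatically $\Gamma$-invariant.

\subsection{Parallel spinors}

By a parallel spinor of $(N,h_u)$ we mean a parallel spinor of the pull-back of $TN$ to $Q$. The next statement extends \cite[Theorem 1.1]{AGK26} to the metrics (\ref{nf}).

\begin{prop}\label{spin}
If the metric (\ref{nf}) has a parallel spinor with Dirac current $V$, then the holonomy algebra of each $h_u$ is a sum of algebras $\mathfrak{su}(r)$, $\mathfrak{sp}(r)$, $\mathfrak g_2$ and $\mathfrak{spin}(7)$. Conversely, suppose that the spaces of parallel spinors of the $h_u$ have constant positive dimension. Then every parallel spinor of $\cS|_{L_0}$ extends to a parallel spinor of (\ref{nf}).
\end{prop}

\begin{proof}
A parallel spinor of $\cS$ restricts to one of $\cS|_{L_u}$. So the holonomy algebra of $h_u$ annihilates a spinor. It annihilates no vector, and the first assertion follows from \cite{Wan89}.

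For the converse, the parallel spinors of $\cS|_{L_u}$ form a smooth bundle over $\R$, by the argument given for $E_u$ in Proposition \ref{product}. Let $\psi$ be a section of this bundle and $\chi=\nabla_Z\psi$. For $X$ tangent to the leaves we have $\nabla_X\chi=R(X,Z)\psi$, and $R(X,Z)$ acts on $\cS$ by the $2$-form $-T(X;\cdot,\cdot)$. This form vanishes for $X=V$, and by (\ref{T}) also for $X\in\R^k$. The cyclic sum of $T$ is zero, and so is its trace $Ric(\cdot,Z)|_\cS$. Hence $\sum_ie_i\cdot T(e_i;\cdot,\cdot)=0$ in the Clifford algebra, for an orthonormal basis $(e_i)$ of $\cS$.

So $\chi$ is a harmonic spinor on the closed Ricci-flat orbifold $N$. By the Lichnerowicz formula it is parallel along the leaves. Thus $\nabla_Z$ is a connection on our bundle over $\R$, and its parallel sections are the required extensions.
\end{proof}

If $N$ is a manifold and all $h_u$ have parallel spinors, the dimension is always constant \cite{AKWW19}. Putting the results together, we arrive at the decomposition theorem.

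\begin{theorem}\label{main}
Let $(M^n,g)$, $n\geq3$, be a closed connected Lorentzian manifold with a vector field $V$. Assume one of the following:
\begin{enumerate}
\item[a)] $V$ is the Dirac current of a parallel spinor $\varphi\neq0$,
\item[b)] $g$ is Ricci-flat and $V$ is a timelike or lightlike Killing field,
\item[c)] $V$ is a lightlike Killing field and $Ric$ is a multiple of $V^\flat\otimes V^\flat$ at every point.
\end{enumerate}
Then $V$ is parallel. If $V$ is timelike, the universal covering is $\R^{1,k}\times N$ with $N$ closed and Ricci-flat. If $V$ is lightlike, the following holds.
\begin{enumerate}
\item The universal covering has the form (\ref{nf}), and a finite covering of $M$ is a twisted product of a closed pp-wave and a compact factor $(Q,h_u,\theta_u)$. Conversely, every twisted product is a closed manifold which satisfies c).
\item The fundamental group of $M$ is virtually polycyclic.
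\item Either all leaves of $V^\perp$ are closed, or the compact factor is independent of $u$ and a finite covering has $f_\gamma=id$.
\item The metric is Ricci-flat if and only if the pp-wave is a plane wave with $\Delta_x\bar H=\bar s$, and $H_1$ is independent of $x$ with $\Delta_NH_1=s_u-\bar s$.
\item In case a) the holonomy algebra of each $h_u$ is a sum of algebras $\mathfrak{su}(r)$, $\mathfrak{sp}(r)$, $\mathfrak g_2$ and $\mathfrak{spin}(7)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Propositions \ref{spinor} and \ref{bochner}, with the discussion of the timelike case between them, show that $V$ is parallel. They leave the lightlike case with (\ref{null}), to which Propositions \ref{normal}, \ref{group}, \ref{ricciflat} and \ref{spin} apply.
\end{proof}

\begin{example}\rm
We construct closed Ricci-flat manifolds with $k=0$. Let $N^m$ be a closed simply connected manifold with holonomy algebra $\mathfrak h=\mathfrak{su}(r)$, $\mathfrak{sp}(r)$, $\mathfrak g_2$ or $\mathfrak{spin}(7)$. Assume that $b_2(N)>0$ and that the smooth premoduli space of such metrics of unit volume has dimension at least two. Calabi--Yau hypersurfaces, Hilbert schemes of K3 surfaces and Joyce's manifolds give examples for each $\mathfrak h$ (cf. \cite{Bea83}, \cite{Joy00}).

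Let $Q\to N$ be a circle bundle with primitive Euler class, so that $Q$ is simply connected. Choose an immersed loop in the premoduli space. In the gauge $\dv\dot h=0$ it becomes a curve of metrics with $\tr\dot h=0$ and $\dot h\neq0$. This curve is periodic up to a diffeomorphism isotopic to the identity. Choose $\theta_u$ as in Definition \ref{factor}. We can parametrize the curve so that
\[
\int_N|\dot h_u|^2=\int_N|F_u|^2 ,
\]
because both sides are positive. Then $\bar s=0$. Let $p$ be the period, and lift the diffeomorphism to a map $f$ of $Q$. The forms $f^*\theta_{u+p}$ and $\theta_u$ differ by an exact form on $N$. Its $u$-derivative is coclosed, so it does not depend on $u$ and can be absorbed into $f$. Hence $(p,f)\in\cA$. With $\Gamma=\Z$ and $\bar H=0$, Proposition \ref{ricciflat} gives a closed Ricci-flat Lorentzian manifold of dimension $m+2$.

Its holonomy algebra is $\mathfrak h\ltimes\R^m$. Indeed, the holonomy algebra of $\cS$ contains $\mathfrak h$. By Proposition \ref{spin} it annihilates all spinors annihilated by $\mathfrak h$, so it equals $\mathfrak h$. The translations in the holonomy algebra of $g$ form an $\mathfrak h$-invariant subspace of $\R^m$. If this subspace were zero, the holonomy algebra would be semisimple and would annihilate a vector transversal to $V^\perp$. This would give a function $w$ on $\tM$ with $V(w)=1$, although the orbits of $V$ are periodic.
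\end{example}

\begin{remark}\rm
\begin{enumerate}
\item Orbifolds cannot be avoided. Let $Q$ be a simply connected Sasakian $5$-manifold over a Ricci-flat K3 orbifold, with contact form $\theta$ (cf. \cite{BG08}). Then $(Q,h,\theta)$ is a compact factor, and $S^1\times Q$ with the metric $2\,du\,\theta+h$ is a twisted product. Lorentzian metrics of special holonomy on circle bundles were considered before in \cite{Lar08}.
\item If $n\leq5$, then $N$ is flat and has no parallel fields, so it is a point. Hence every closed Ricci-flat Lorentzian manifold of dimension at most five with a lightlike Killing field is a quotient of a plane wave. For pp-waves this is due to \cite{LS16}. Compactness cannot be replaced by geodesic completeness here, by Cairo's counterexample to the Ehlers--Kundt conjecture \cite{Cai26}.
\item By Proposition \ref{spinor} the theorem covers all Killing spinors with real Killing number on closed Lorentzian manifolds. It does not treat imaginary Killing numbers. Like its Riemannian model, it also does not list the factors themselves. Already for locally symmetric plane waves, the existence of cocompact groups $\Gamma$ is an arithmetic question (cf. \cite{KO19}, \cite{HKMZ}).
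\end{enumerate}
\end{remark}

\end{document}
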